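\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\dc}{\partial^{\mathsf c}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title{On a semialgebraic version of Hilbert's third problem}
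\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a Euclidean space, polytopes are classified up to cutting and translating by Hadwiger's invariants. In dimension three, they are classified up to cutting and rigid motions by volume and Dehn's invariant. Here, we solve both classification problems for arbitrary bounded semialgebraic sets, with semialgebraic cuts. In particular, we obtain in every dimension a complete system of translation invariants, indexed by flags of real algebraic varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be an oriented Euclidean vector space of dimension $n$, and let $G$ be a group of rigid motions\footnote{Rigid motions are isometries preserving the orientation. For reflections, see Remark~\ref{rem:refl}.} containing the translations. We call \emph{solid} a bounded semialgebraic subset of $V$, and we neglect subsets of dimension less than $n$. Two solids are \emph{scissors congruent}, written $A\sim_G B$, if there are finite partitions into solids
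\[
A=A_1\sqcup\dots\sqcup A_r,\qquad B=g_1A_1\sqcup\dots\sqcup g_rA_r,\qquad g_i\in G.
\]
The problem is to find a complete system of invariants for this relation.

For polytopes, and polytopal pieces, this is the extended form of Hilbert's third problem. If $G$ is the group of translations, Hadwiger's invariants are complete. This is due to Hadwiger--Glur \cite{HG51} for $n=2$, to Hadwiger \cite{Had68} for $n=3$, and to Jessen--Thorup \cite{JT78} and Sah \cite{Sah79} in general. If $G$ is the group of all rigid motions, volume and Dehn's invariant \cite{Deh01} are complete for $n=3$ by Sydler \cite{Syd65}, and for $n=4$ by Jessen \cite{Jes72}. See \cite{KKT26} for a recent account.

For curved figures, Dubins--Hirsch--Karush \cite{DHK63} treated the plane, with cuts along Jordan arcs. They showed that two strictly convex figures are scissors congruent if and only if they have the same area and scissors congruent boundaries. If Borel pieces are allowed, any two solids of the same positive volume are equivalent (see \cite{Lac92,MU17}). We know of no earlier classification of curved solids under tame cuts for $n\geq3$.

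Two difficulties arise there. When one cuts out a piece along a curved face in order to move it, the cut creates new curved faces. Moreover, a curved face may slide along itself, as a cylinder does. We handle both by replacing semialgebraic chains with polyhedral ones, in a way which is additive and commutes with boundaries and with all isometries. We call this operation \emph{straightening}.

The paper proceeds as follows.

In \S\ref{se:not} we fix notations and state the results on polytopes that we use. The straightening is constructed in \S\ref{se:str}, for families of chains parametrized by a variety.

In \S\ref{se:tr} we attach an invariant to each suitable flag of real algebraic varieties. Flags of linear subspaces give back Hadwiger's invariants. We prove that, in any dimension, \emph{two solids are scissors congruent by translations if and only if these invariants agree} (Theorem~\ref{th:tr}).

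In \S\ref{se:mot} we extend Dehn's invariant to curved solids in $\R^3$. We prove that \emph{two such solids are scissors congruent by rigid motions if and only if they have the same volume, the same Dehn invariant, and equivalent curved boundaries} (Theorem~\ref{th:DS}). The last condition is made explicit in Proposition~\ref{pro:faces}. For arbitrary $n$ and $G$, we obtain a reduction to polytopes and to curved boundaries (Corollary~\ref{cor:red}), but not a list of invariants.

Appendix~\ref{se:fill} contains a result on equivariant fillings of polyhedral cycles, on which the straightening rests. Appendix~\ref{se:canc} adapts Zylev's cancellation theorem to solids.

\section{Notations and preliminaries}\label{se:not}

Our references are \cite{BCR98} for semialgebraic sets, \cite[\S4.1]{Fed69} for currents, and \cite[\S3]{HLTV11} for semialgebraic chains (see also \cite[\S9.2]{KS90}). The treatment of scissors congruence through coinvariants of chain groups is that of Dupont and Sah (see \cite{Dup01}).

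A \emph{variety} is an irreducible real algebraic subset of a Euclidean space. A \emph{flat} is an affine subspace. A variety is \emph{curved} if it is not a flat.

\subsection{Chains}

For a semialgebraic set $X$, let $C_q(X)$ be the group of currents generated by integration over the bounded, oriented, semialgebraic $C^1$-submanifolds of dimension $q$ contained in $X$. These groups are torsion free. Chains are stable under boundaries, products, and direct images by smooth semialgebraic maps. The support of a non-zero $q$-chain is semialgebraic of dimension $q$.

For a variety $Z$ of dimension $q$, set $C(Z)=C_q(Z)$. The support of a non-zero element of $C(Z)$ is Zariski dense in $Z$. Zariski closure preserves dimension, and distinct varieties of dimension $q$ meet in smaller dimension. Hence, if $X$ is algebraic,
\begin{equation}\label{eq:dec}
C_q(X)=\bigoplus_{Z\subset X,\ \dim Z=q}C(Z).
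\end{equation}
We denote by $\pr_Z$ the projections.

For a flat $E$, let $P_q(E)\subset C_q(E)$ be the group of \emph{polyhedral} chains, generated by the affine simplices. It is the direct sum of the groups $P(L)=P_q(L)$, for $L\subset E$ a flat of dimension $q$. We set $P_{-1}(E)=\Z$, and use the augmentation as boundary in degree $0$. The resulting complex is exact, as one sees by taking cones. It follows that
\begin{equation}\label{eq:uniq}
\text{if $\dim E\leq q$, a cycle of $P_{q-1}(E)$ bounds a unique element of $P_q(E)$.}
\end{equation}

\subsection{Coinvariants}\label{sse:coinv}

Let a group $\Gamma$ act on an abelian group $M$. We write $x\equiv_\Gamma y$ if $x-y$ is a sum of elements $gm-m$, with $g\in\Gamma$ and $m\in M$. Equivariant homomorphisms preserve this relation.

Assume that $\Gamma$ permutes the summands of a decomposition $M=\bigoplus_Z M_Z$, and denote by $\Gamma_Z$ the stabilizer of the index $Z$. The following facts are formal.
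\begin{itemize}
\item[(a)] To give an equivariant homomorphism defined on $M$ amounts to giving a $\Gamma_Z$-equivariant one on $M_Z$, for one $Z$ in each orbit.
\item[(b)] One has $x\equiv_\Gamma0$ if and only if $\sum_{g\in\Gamma_Z\backslash\Gamma}\pr_Z(gx)\equiv_{\Gamma_Z}0$ in $M_Z$, for one $Z$ in each orbit. Here, the choice of coset representatives is irrelevant.
\item[(c)] If $\Gamma$ is finite and all the $\Gamma_Z$ are trivial, then $x\equiv_\Gamma0$ if and only if $\sum_{g\in\Gamma}gx=0$.
\end{itemize}

Isometries act on chains by direct image. We denote by $\tau_a$ the translation by $a$, and identify a vector space with its group of translations. A solid $A$ defines a chain $[A]\in C(V)$. We prove in Appendix~\ref{se:canc} the following.

\begin{lemma}\label{lem:canc}
One has $A\sim_GB$ if and only if $[A]\equiv_G[B]$ in $C(V)$.
\end{lemma}

\subsection{Polytopes}

Let $\bL=(V=L_0\supset\dots\supset L_k)$ be a sequence of linear subspaces, with $L_i$ of codimension $i$ and $L_k$ oriented. The \emph{Hadwiger invariant} of a convex polytope $\Pi$ is
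\[
H_\bL(\Pi)=\sum\pm\vol(F_k).
\]
The sum runs over the sequences of faces $\Pi=F_0\supset\dots\supset F_k$ such that $F_i$ spans a translate of $L_i$. The sign compares the orientation of $L_k$ with that induced on $F_k$ by successive boundaries (see e.g.\ \cite[\S1.3]{LL19}). For $k=0$, this is the volume.

If $n=3$, the \emph{Dehn invariant} is $D(\Pi)=\sum_e|e|\otimes\alpha_e\in\R\otimes_\Z(\R/\pi\Q)$, where $e$ runs over the edges and $\alpha_e$ is the dihedral angle. Both invariants extend additively to $P(V)$.

\begin{theorem}\label{th:poly}
Let $\beta\in P(V)$.
\begin{itemize}
\item[(i)] {\rm(\cite{JT78,Sah79})} If $H_\bL(\beta)=0$ for all $\bL$, then $\beta\equiv_V0$ in $P(V)$.
\item[(ii)] {\rm(\cite{Syd65}, see also \cite{Dup01})} Let $n=3$, and let $G$ be the group of all rigid motions. If $\vol(\beta)=0$ and $D(\beta)=0$, then $\beta\equiv_G0$ in $P(V)$.
\end{itemize}
\end{theorem}

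These results are usually stated for pairs of polytopes. The above form follows by translating the simplices of $\beta$ apart.

\subsection{Semialgebraic groups of isometries}

\begin{lemma}\label{lem:core}
Let $W$ be a Euclidean vector space, and $\Gamma$ a semialgebraic subgroup of $\Isom(W)$. Then $\Gamma$ is closed, its translations form a linear subspace $U$, and $\Gamma$ preserves a translate of $U$.
\end{lemma}

\begin{proof}
A semialgebraic subgroup has interior points in its closure, and is therefore closed. Thus $U$ is a closed subgroup of $W$ with finitely many components, that is, a linear subspace. The image of $\Gamma$ in the orthogonal group is also semialgebraic, hence compact. It is isomorphic to $\Gamma/U$ as a Lie group. The affine action of the compact group $\Gamma/U$ on $W/U$ has a fixed point, by averaging.
\end{proof}

\section{Straightening}\label{se:str}

We construct here an equivariant retraction of semialgebraic chains onto polyhedral chains, together with a homotopy. The scheme of the proof is that of acyclic models \cite{EM53} and of equivariant obstruction theory \cite{Bre67}. It applies because the stabilizer of a variety preserves a flat of no larger dimension.

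\subsection{Chains in families}

Let $W$ be a Euclidean vector space of dimension $m$, and $S$ a variety of dimension $b$. The group $\Isom(W)$ acts on the variety $W\times S$. Denote by $p\colon W\times S\to S$ the projection.

The chains whose support has an image of dimension less than $b$ in $S$ form a subcomplex $N_\bullet$ of $C_\bullet(W\times S)$. For $q\geq0$, set
\begin{equation}\label{eq:rel}
\cC_q=C_{b+q}(W\times S)/N_{b+q}\simeq\bigoplus_ZC(Z).
\end{equation}
Here $Z$ runs over the subvarieties of $W\times S$ with $\dim Z=b+q$ and $\dim p(Z)=b$. The isomorphism follows from \eqref{eq:dec} and the Zariski density of supports. Set $\cC_{-1}=C(S)$, and use $p_*$ as boundary in degree $0$. This gives a complex, with $\cC_m=C(W\times S)$ and $\cC_{m+1}=0$.

Set $\cP_q=P_q(W)\otimes C(S)$. Since $\beta\times\partial\gamma$ belongs to $N_\bullet$ for $\gamma\in C(S)$, there is a morphism of complexes
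\[
\iota\colon\cP_\bullet\to\cC_\bullet,\qquad\beta\otimes\gamma\mapsto\beta\times\gamma,
\]
which is the identity in degree $-1$.

\subsection{Cones over a flat}

For a flat $F\subset W$, denote by $\pi_F$ the orthogonal projection onto $F$, as well as its product with $\id_S$. Set
\[
K_F(c)=\phi_*([0,1]\times c),\qquad\phi(t,x,y)=\bigl((1-t)\pi_F(x)+tx,\,y\bigr).
\]
The operator $K_F$ preserves $N_\bullet$, and commutes with the isometries preserving $F$.

\begin{lemma}\label{lem:cone}
If $z\in\cC_q$ is a cycle and $\dim F\leq q$, then $z=\partial K_Fz$.
\end{lemma}

\begin{proof}
The homotopy formula gives $\partial K_Fz=z-\pi_{F*}z$ in $\cC_q$. We have to show that $z'=\pi_{F*}z$ vanishes.

If $F$ is a point, then $z'=F\times p_*z$. This vanishes by dimension if $q>0$, and because $z$ is a cycle if $q=0$. In general, take $x\in F$ and apply this case to the cycle $z'$. One gets $z'=\partial K_{\{x\}}z'$. But $K_{\{x\}}z'$ is a chain of dimension $b+q+1$ in $F\times S$, hence is zero.
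\end{proof}

\subsection{The retraction}

\begin{theorem}\label{th:str}
There are $\Isom(W)$-equivariant homomorphisms $\rho\colon\cC_q\to\cP_q$ and $h\colon\cC_q\to\cC_{q+1}$, for $q\geq-1$, such that
\[
\partial\rho=\rho\,\partial,\qquad\id-\iota\rho=\partial h+h\partial,\qquad\rho\,\iota=\id,\qquad h\,\iota=0.
\]
\end{theorem}

\begin{proof}
In degree $-1$, take $\rho=\id$ and $h=0$. Let $q\geq0$, and assume that the maps are constructed in smaller degrees. By \S\ref{sse:coinv}\,(a), it is enough to define them on one summand $C(Z)$ of \eqref{eq:rel} in each orbit, equivariantly for the stabilizer $\Gamma_Z$ of $Z$.

\smallskip\noindent(i)
The group $\Gamma_Z$ is semialgebraic. Let $U$ be its space of translations. The fibers of $Z\to p(Z)$ are unions of translates of $U$, so that $\dim U\leq q$. By Lemma~\ref{lem:core}, $\Gamma_Z$ preserves a flat $F$ with $\dim F\leq q$. If $Z=L\times S$ for a flat $L$, we choose $F=L$.

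\smallskip\noindent(ii)
Proposition~\ref{pro:fill} provides a $\Gamma_Z$-equivariant homomorphism $\sigma$, defined on the cycles of $P_{q-1}(W)$, with $\partial\sigma=\id$. Since $C(S)$ is torsion free, $\sigma\otimes\id$ is defined on all the cycles of $\cP_{q-1}$. For $c\in C(Z)$, set
\[
\rho c=(\sigma\otimes\id)(\rho\,\partial c),\qquad z=c-\iota\rho c-h\partial c,\qquad hc=K_Fz.
\]
These maps are additive and $\Gamma_Z$-equivariant, and $\partial\rho c=\rho\,\partial c$. The induction hypothesis gives
\[
\partial z=\partial c-\iota\rho\,\partial c-\partial h\partial c=0.
\]
Hence $\partial hc=z$ by Lemma~\ref{lem:cone}, which is the second identity.

\smallskip\noindent(iii)
Let $Z=L\times S$ and $c=\beta\times\gamma$, with $\beta\in P(L)$. By induction, $\rho\,\partial c=\partial\beta\otimes\gamma$ and $h\partial c=0$. As $\sigma$ sends cycles in $F=L$ to chains in $L$, one has $\sigma\partial\beta=\beta$ by \eqref{eq:uniq}. Thus $\rho c=\beta\otimes\gamma$, $z=0$ and $hc=0$.
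\end{proof}

Since $\cC_{m+1}=0$, we get in top degree
\begin{equation}\label{eq:top}
c=\iota\rho c+h\partial c\qquad\text{for }c\in C(W\times S).
\end{equation}

\section{Translations}\label{se:tr}

We now define Hadwiger invariants for curved solids. Their completeness is proved by induction on the faces, each face being viewed as a family of chains in a vector space.

\subsection{Flags of varieties}

Let $Y\subset V$ be a variety. By Lemma~\ref{lem:core}, the translations preserving $Y$ form a linear subspace $W_Y$. One has $Y=W_Y\times S_Y$, where $S_Y=Y\cap W_Y^\perp$ is a variety preserved by no non-zero translation.

Orient $W_Y$, and let $dw$ be its volume form. For $c\in C(Y)$, define a current on $W_Y^\perp$ by
\[
\Bigl(\int_{W_Y}c\Bigr)(\eta)=c(dw\wedge\eta).
\]
It is carried by $S_Y$, and its density at $y\in S_Y$ is the signed volume of the slice of $c$ by $y+W_Y$. It does not change if $c$ is translated by an element of $W_Y$.

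\begin{definition}
A \emph{flag} in $Y$ is a sequence of varieties $\bY=(Y=Y_0\supset\dots\supset Y_k)$, with $k\geq0$, such that for $i<k$
\[
\dim Y_{i+1}=\dim Y_i-1,\qquad\dim(Y_{i+1}+W_{Y_i})=\dim Y_i.
\]
We write for short $W_i=W_{Y_i}$.
\end{definition}

The set $Y_{i+1}+W_i$ is Zariski dense in $Y_i$. Hence a translation preserving $Y_{i+1}$ preserves $Y_i$. As $W_i$ does not preserve $Y_{i+1}$, one has
\begin{equation}\label{eq:strict}
W_0\supsetneq W_1\supsetneq\dots\supsetneq W_k.
\end{equation}

\begin{definition}
For $c\in C(Y)$, set $\partial_\bY c=\pr_{Y_k}\partial\cdots\pr_{Y_1}\partial c\in C(Y_k)$, and
\[
H_\bY(c)=\sum_{a\in W_0/W_k}\ \int_{W_k}\partial_\bY(\tau_ac).
\]
For a solid $A$ and a flag $\bY$ in $V$, set $H_\bY(A)=H_\bY([A])$.
\end{definition}

By \eqref{eq:strict}, each term depends only on the class of $a$. One has $\partial_\bY\tau_a=\tau_a\partial_{\bY-a}$, and $\partial_{\bY'}c$ vanishes for all but finitely many flags $\bY'$. Thus the sum is finite, and $c$ has only finitely many non-zero invariants up to translation of the flag. Clearly, $H_\bY$ is additive and $W_0$-invariant. For a flag $\bL$ of linear subspaces, it restricts on polyhedral chains to the classical invariant $H_\bL$.

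\begin{example}
Let $n=3$. Besides the volume, the non-trivial invariants are as follows. Everything is counted with signs, and summed over translates.
\begin{itemize}
\item[(i)] If $Y_1$ is a plane, one gets the area of the faces on it, the length of their edges on a given line, and the chain formed by their edges on a given curved variety.
\item[(ii)] If $Y_1$ is a curved cylinder, one gets the length cut out by the faces on each ruling, and the chain formed by their edges on a given curve other than a ruling.
\item[(iii)] For any other surface $Y_1$, one gets the chain formed by the faces on it.
\end{itemize}
\end{example}

\subsection{Completeness}

\begin{theorem}\label{th:tr}
Two solids $A,B\subset V$ are scissors congruent by translations if and only if $H_\bY(A)=H_\bY(B)$ for every flag $\bY$ in $V$.
\end{theorem}

The condition is clearly necessary. By Lemma~\ref{lem:canc}, its sufficiency is the case $Y=V$ of the next statement.

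\begin{proposition}
Let $Y\subset V$ be a variety, and $c\in C(Y)$. If $H_\bY(c)=0$ for every flag $\bY$ in $Y$, then $c\equiv_{W_Y}0$ in $C(Y)$.
\end{proposition}

\begin{proof}
We use the notations of \S\ref{se:str} with $W=W_Y$ and $S=S_Y$, and argue by induction on $m=\dim W$. If $m=0$, then $c=H_{(Y)}(c)=0$. Let $m>0$.

\smallskip\noindent(i)
The summands $C(Z)$ of $\cC_{m-1}$ correspond exactly to the flags $(Y,Z)$. By \eqref{eq:strict}, the stabilizer of $Z$ in $W$ is $W_Z$, and $\dim W_Z<m$. Choose coset representatives, and set
\[
c_Z=\sum_{a\in W/W_Z}\pr_Z\partial(\tau_ac).
\]
For any flag $(Z,Y_2,\dots,Y_k)$ in $Z$, the definitions give
\[
H_{(Z,Y_2,\dots,Y_k)}(c_Z)=H_{(Y,Z,Y_2,\dots,Y_k)}(c)=0.
\]
Thus $c_Z\equiv_{W_Z}0$ by induction. By \S\ref{sse:coinv}\,(b), one has $\partial c\equiv_W0$ in $\cC_{m-1}$. Then \eqref{eq:top} implies
\[
c\equiv_W\iota\rho c.
\]
In particular, all the invariants of $\iota\rho c$ vanish.

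\smallskip\noindent(ii)
After subdividing, write $\rho c=\sum_j\beta_j\otimes[S_j]$. Here $\beta_j\in P(W)$, and the $S_j\subset S$ are disjoint, non-empty, oriented submanifolds of dimension $b$.

Let $\bL$ be a flag of linear subspaces of $W$. The translations preserving $L_i\times S$ are those of $L_i$, so that $\bY=(L_i\times S)_i$ is a flag in $Y$. One has $\partial_\bY(\beta\times\gamma)=(\partial_\bL\beta)\times\gamma$, and hence
\[
0=H_\bY(\iota\rho c)=\sum_jH_\bL(\beta_j)\,[S_j].
\]
The currents $[S_j]$ are linearly independent over $\R$. Therefore $H_\bL(\beta_j)=0$ for all $j$ and $\bL$. By Theorem~\ref{th:poly}\,(i), applied in $W$, one has $\beta_j\equiv_W0$. Thus $\iota\rho c\equiv_W0$.
\end{proof}

\section{Rigid motions}\label{se:mot}

In this section we apply Theorem~\ref{th:str} with $W=V$ and $S$ a point, and we omit $\iota$ from the notation. We first reduce the general problem to polytopes and to curved faces, and then solve it in dimension three.

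\subsection{The curved boundary}

Let $C^{\mathsf c}(V)$ be the direct sum of the groups $C(Y)$, for $Y\subset V$ a curved variety of dimension $n-1$. The \emph{curved boundary} $\dc c$ of $c\in C(V)$ is the component of $\partial c$ in $C^{\mathsf c}(V)$.

\begin{proposition}\label{pro:split}
There is an $\Isom(V)$-equivariant homomorphism $s\colon C^{\mathsf c}(V)\to C(V)$ such that
\[
c=\rho c+s\,\dc c\qquad\text{for }c\in C(V).
\]
\end{proposition}

\begin{proof}
If $n\leq1$ all chains are polyhedral, and one takes $s=0$. Let $n\geq2$. By induction, each affine hyperplane $L$ carries a map $s_L$, transported from $\R^{n-1}$ by an isometry. By equivariance, $s_L$ does not depend on this isometry. Thus $gs_L=s_{gL}\,g$ for $g\in\Isom(V)$.

For $\gamma\in C^{\mathsf c}(V)$, let $d_L\gamma$ be the component of $\partial\gamma$ in $C^{\mathsf c}(L)$. A curved variety of dimension $n-2$ lies in at most one hyperplane. Hence $d_L\gamma=0$ for all but finitely many $L$, and we can set
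\[
s\gamma=h\gamma-\sum_Lh\,s_Ld_L\gamma.
\]

Write $\partial c=\gamma+\sum_Lc_L$, with $\gamma=\dc c$ and $c_L\in C(L)$. Taking the component of $\partial\partial c=0$ in $C^{\mathsf c}(L)$, one finds that the curved boundary of $c_L$ in $L$ is $-d_L\gamma$. Thus $c_L+s_Ld_L\gamma$ is polyhedral, and is killed by $h$. This gives $h\partial c=s\gamma$, and one concludes by \eqref{eq:top}.
\end{proof}

The maps $\dc$, $\rho$ and $s$ being equivariant, Lemma~\ref{lem:canc} gives

\begin{corollary}\label{cor:red}
One has $A\sim_GB$ if and only if $\dc[A]\equiv_G\dc[B]$ in $C^{\mathsf c}(V)$ and $\rho[A]\equiv_G\rho[B]$ in $P(V)$.
\end{corollary}

\subsection{The Dehn invariant}

For the rest of this section, $V=\R^3$ and $G$ is the group of all rigid motions. Curves and surfaces are varieties of dimension one and two.

A curved face may contain a straight edge, along which its tangent plane turns. We therefore need a substitute for the dihedral angle. For a line $\ell$, let $\Theta_\ell$ be the set of planes containing $\ell$, modulo the rotations about $\ell$ of angle in $\pi\Q$. An orientation of $\ell$ makes $\Theta_\ell$ a torsor under $\R/\pi\Q$. Say that $\ell$ \emph{borders} a surface $Y$ if $\pr_\ell\partial C(Y)\neq0$.

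\begin{lemma}
If $\ell$ borders $Y$, the stabilizer $\Gamma$ of $(\ell,Y)$ in $\Isom(V)$ fixes a point of $\Theta_\ell$.
\end{lemma}

\begin{proof}
If $\Gamma$ contains no non-zero translation, it fixes a point by Lemma~\ref{lem:core}, and hence the projection $x$ of this point on $\ell$. Otherwise $\Gamma$ contains all the translations along $\ell$, which act trivially on $\Theta_\ell$, and we take any $x\in\ell$. In both cases, it is enough to consider the stabilizer $\Gamma_x$, a closed subgroup of $\mathrm O(1)\times\mathrm O(2)$.

Suppose that $\Gamma_x$ is infinite. Then it contains the rotations about $\ell$. Thus $Y\setminus\ell$ is obtained by rotating a one-dimensional semialgebraic subset of an open half-plane, and its closure meets $\ell$ in a finite set. This closure supports every element of $C(Y)$, so that $\ell$ does not border $Y$.

Hence $\Gamma_x$ acts on the normal plane through a finite cyclic or dihedral group. Its rotations act trivially on $\Theta_\ell$. If it contains a reflection, the mirror gives a fixed point.
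\end{proof}

We can thus choose points $\theta(\ell,Y)\in\Theta_\ell$, for $\ell$ bordering $Y$, equivariantly for $\Isom(V)$. If $Y$ is a plane, we take $\theta(\ell,Y)=Y$.

\begin{definition}
Let $c\in C(V)$. Orient each line $\ell$, pick $\theta_\ell\in\Theta_\ell$, and denote by $\lambda_{\ell,Y}(c)$ the signed length of $\pr_\ell\partial\pr_Y\partial c$. Set
\[
D(c)=\sum_{\ell,Y}\lambda_{\ell,Y}(c)\otimes\bigl(\theta(\ell,Y)-\theta_\ell\bigr)\ \in\ \R\otimes_\Z(\R/\pi\Q).
\]
For a solid $A$, set $D(A)=D([A])$.
\end{definition}

Since $\partial\partial c=0$, one has $\sum_Y\lambda_{\ell,Y}(c)=0$. Hence $D$ does not depend on $\theta_\ell$. Reversing $\ell$ changes the sign of both factors. It follows that $D$ is additive and that $D(gc)=\det(g)D(c)$ for $g\in\Isom(V)$. An edge $e$ of a convex polytope lies on two faces, with signed lengths $\pm|e|$, and contributes $|e|\otimes\alpha_e$. Thus $D$ extends the classical invariant.

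\begin{theorem}\label{th:DS}
Two solids $A,B\subset\R^3$ are scissors congruent by rigid motions if and only if
\[
\vol(A)=\vol(B),\qquad D(A)=D(B),\qquad\dc[A]\equiv_G\dc[B].
\]
\end{theorem}

\begin{proof}
The conditions are necessary by additivity and equivariance. Assume that they hold, and set $c=[A]-[B]$. Proposition~\ref{pro:split} gives $c\equiv_G\rho c$. As $\vol$ and $D$ are $G$-invariant, they vanish on the polyhedral chain $\rho c$. By Theorem~\ref{th:poly}\,(ii), one has $\rho c\equiv_G0$. One concludes by Lemma~\ref{lem:canc}.
\end{proof}

The proof also shows that, when the third condition holds, $D(A)-D(B)=D(\rho c)$ does not depend on the choice of the points $\theta(\ell,Y)$.

\begin{example}
Consider the regular tetrahedron $\Pi=\{|x+y|\leq1+z,\ |x-y|\leq1-z\}$, and set $A=\Pi\cap\{z\leq xy\}$. The half-turn $(x,y,z)\mapsto(-x,y,-z)$ exchanges $A$ with $\Pi\setminus A$. It also exchanges the halves $\pm x\geq0$ of the curved face, reversing their orientations. Thus $\dc[A]\equiv_G0$, whereas $D(A)=\frac12D(\Pi)\neq0$.
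\end{example}

\begin{remark}\label{rem:refl}
Corollary~\ref{cor:red} and Theorem~\ref{th:DS} remain true, with the same proofs, if reflections are allowed. One only has to let an isometry $g$ act on chains by $\det(g)\,g_*$.
\end{remark}

\subsection{Invariants of the curved faces}

By \S\ref{sse:coinv}\,(b), the third condition of Theorem~\ref{th:DS} splits into finitely many conditions of the form $c\equiv_\Gamma0$ in $C(Y)$. Here $Y$ is a curved surface, and $\Gamma$ its stabilizer in $G$. The translations in $\Gamma$ form a space of dimension at most one, so that Lemma~\ref{lem:core} leaves four cases:
\begin{itemize}
\item[(A)] $\Gamma$ is finite;
\item[(B)] the identity component $T$ of $\Gamma$ consists of the translations along a line, or of the rotations about a line;
\item[(C)] $Y$ is a circular cylinder, and we denote by $T$ its group of translations;
\item[(D)] $Y$ is a sphere.
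\end{itemize}

In cases (B) and (C), let $\Sigma$ be the section of $Y$ by a plane, or an open half-plane, orthogonal to the orbits of $T$. Then $Y\simeq T\times\Sigma$ outside the axis of rotation, if there is one. Call a curve in $Y$ \emph{special} if it is an orbit of $T$, or lies in a plane orthogonal to the orbits. In case (D), call special the great circles. For $c\in C(Y)$, let $\delta c$ be the component of $\partial c$ in the sum $M$ of the groups $C(Z)$, for $Z\subset Y$ a non-special curve.

\begin{lemma}\label{lem:faces}
\begin{itemize}
\item[(i)] In case {\rm(B)}, the finite group $\Gamma/T$ acts freely on $\Sigma$ outside a finite set.
\item[(ii)] A non-special curve $Z$ is either a circle on a sphere, or has a finite stabilizer $\Gamma_Z$, which acts freely outside a finite set.
\item[(iii)] The map $\delta\colon C(Y)\to M$ has a $\Gamma$-equivariant section $r$.
\end{itemize}
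\end{lemma}

\begin{proof}
(i) The group $\Gamma$ acts by isometries on the plane or half-plane $V/T$. The kernel is $T$, since $\Gamma$ preserves the orientation of $V$. A non-trivial isometry of $V/T$ with infinitely many fixed points is a reflection, whose fixed set lifts to a plane. This plane cannot meet $Y$ in dimension two.

\smallskip\noindent(ii)
If $\Gamma_Z$ is infinite, it contains by Lemma~\ref{lem:core} the translations along a line, or the rotations about a line. Then $Z$ is an orbit or the axis, and so is special, or a circle in case (D). If a non-trivial element of $\Gamma_Z$ fixes infinitely many points of $Z$, it is a rotation with axis $Z$. In cases (C) and (D), there is no non-special line. In case (B), this rotation belongs to $T$ by (i), and its axis is special.

\smallskip\noindent(iii)
We use \S\ref{sse:coinv}\,(a). To an arc of a small circle, associate the sector joining it to the nearer pole. For the other curves, (ii) gives a semialgebraic subset $Z'\subset Z$ whose images by $\Gamma_Z$ partition $Z$ up to a finite set. It is then enough to define $r$ additively on $C_1(Z')$.

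In case (D), take the geodesic cone from a point whose antipode is not on $Z$. In cases (B) and (C), cut the chain into arcs which are graphs over intervals of $\Sigma$ and do not cross $\Sigma$. Then take the signed regions between these graphs and $\Sigma$, counting angles in $[0,2\pi)$ if $T$ is a group of rotations. In each case, the additional boundary lies on special curves.
\end{proof}

For $c\in C(Y)$, the chain $c-r\delta c$ belongs to $Q=\ker\delta$. In cases (B) and (C), an element of $Q$ is constant on the cells of a finite grid, so that $Q=C_1(T)\otimes C_1(\Sigma)$. In case (D), $Q$ is generated by the spherical polygons.

We define an additive, $\Gamma$-invariant quantity $\mu(c)$ as follows.
\begin{itemize}
\item[(B)] $\mu(c)=\sum_{g\in\Gamma/T}\int_Tgc$. Here $\int_Tc$ is the function, defined on $\Sigma$ outside a finite set, giving the signed length or angle of the slices of $c$ by the orbits.
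\item[(C)] $\mu(c)=\sum_in_i\,t_i\otimes\alpha_i\in\R\otimes_\Z\R$, where $c-r\delta c=\sum_in_i[R_i]$ for rectangles $R_i$ of height $t_i$ and angle $\alpha_i$. On $Q$, this is Dehn's invariant for rectangles \cite{Deh03}.
\item[(D)] $\mu(c)$ is the signed area of $c$.
\end{itemize}

\begin{proposition}\label{pro:faces}
Let $c\in C(Y)$. In case {\rm(A)}, one has $c\equiv_\Gamma0$ if and only if $\sum_{g\in\Gamma}gc=0$. In the other cases, one has $c\equiv_\Gamma0$ if and only if
\begin{itemize}
\item[(i)] $\mu(c)=0$,
\item[(ii)] $\sum_{g\in\Gamma}\pr_Z\partial(gc)=0$ for each non-special curve $Z$ with finite stabilizer,
\item[(iii)] in case {\rm(D)}, the edges of $c$ on small circles of any given radius have total signed length zero, each circle being oriented as the boundary of its smaller cap.
\end{itemize}
\end{proposition}

\begin{proof}
In case (A), $\Gamma$ acts freely on $Y$ outside finitely many lines. It has there a semialgebraic fundamental domain, and \S\ref{sse:coinv}\,(c) applies.

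In the other cases, conditions (ii) and (iii) mean that $\delta c\equiv_\Gamma0$, by Lemma~\ref{lem:faces}\,(ii) and \S\ref{sse:coinv}. Thus the conditions are necessary. If they hold, then $c\equiv_\Gamma c-r\delta c$, and we may assume that $c\in Q$.

In case (B), $\int_T$ identifies the $T$-coinvariants of $Q$ with $\R\otimes C_1(\Sigma)$. One concludes by Lemma~\ref{lem:faces}\,(i) and \S\ref{sse:coinv}\,(c). In case (C), $\mu$ identifies with $\R\otimes_\Z\R$ the coinvariants of $Q$ under translations along, and rotations about, the axis. In case (D), it is classical that the area identifies the $\mathrm{SO}(3)$-coinvariants of $Q$ with $\R$ (see \cite{Dup01}).
\end{proof}

\appendix

\section{Complements on polyhedral chains}\label{se:fill}

The cone $K_F$ of a polyhedral chain need not be polyhedral: a segment and a line in general position in $\R^3$ give a piece of a hyperbolic paraboloid. The following result replaces Lemma~\ref{lem:cone} in the polyhedral setting.

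\begin{proposition}\label{pro:fill}
Let $\Gamma$ be a group acting by isometries on a flat $E$, and preserving a flat $F\subset E$. For $q\geq\dim F$, there is a $\Gamma$-equivariant homomorphism $\sigma$ from the cycles of $P_{q-1}(E)$ to $P_q(E)$, such that $\partial\sigma=\id$. Moreover, $\sigma$ sends cycles in $F$ to chains in $F$.
\end{proposition}

\begin{proof}
We argue by induction on $\dim F$, for all $E$ and $\Gamma$. Let $\pi$ be the orthogonal projection onto $F$, acting as the identity on $P_{-1}(E)$. For a flat $L\subset E$, denote by $E_L$ the affine span of $L\cup F$.

\smallskip\noindent(i)
Let us construct equivariant homomorphisms $k\colon P_j(E)\to P_{j+1}(E)$ such that
\[
\partial k+k\partial=\id-\pi_*,\qquad k(P(L))\subset P_{j+1}(E_L)\quad\text{for }\dim L=j.
\]
Take $k=0$ for $j=-1$, and proceed by induction on $j$. By \S\ref{sse:coinv}\,(a), it is enough to define $k$ on $P(L)$, equivariantly for the stabilizer $\Gamma_L$. For $\beta\in P(L)$, the chain
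\[
z=\beta-\pi_*\beta-k\partial\beta
\]
is a cycle of $P_j(E_L)$.

\smallskip\noindent(i-a)
Assume that the direction of $F$ is contained in that of $L$. This always holds if $F$ is a point. Then $\dim E_L\leq j+1$. By \eqref{eq:uniq}, $z$ bounds a unique chain in $E_L$, and we take it as $k\beta$.

\smallskip\noindent(i-b)
Otherwise, let $F_L$ be the set of points of $L$ at minimal distance from $F$. This is a flat, whose direction is the intersection of those of $L$ and $F$. Hence $\dim F_L<\dim F$ and $\dim F_L\leq j$. The group $\Gamma_L$ preserves $E_L$ and $F_L$. The proposition, applied to these data in degree $j+1$, gives a map $\sigma_L$. We set $k\beta=\sigma_Lz$.

\smallskip\noindent(ii)
The map $k$ vanishes on the chains in $F$. Indeed, for $L\subset F$ one has $z=0$, by induction on $j$.

Let now $z$ be a cycle of $P_{q-1}(E)$. Since $\dim F\leq q$, the cycle $\pi_*z$ bounds a unique chain $u(z)\in P_q(F)$. Then $\sigma z=kz+u(z)$ has the required properties.
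\end{proof}

\section{Complements on cancellation}\label{se:canc}

The argument below is Zylev's \cite{Zyl65}. It applies to solids because they are Jordan measurable. We write $\sim$ for $\sim_G$, and form disjoint unions by translating solids apart.

\begin{proof}[Proof of Lemma~\ref{lem:canc}]
It is clear that $A\sim B$ implies $[A]\equiv_G[B]$. Conversely, assume that $[A]\equiv_G[B]$. Then $A$ and $B$ have the same volume, which we may assume positive. There are solids $R_i$ and elements $g_i\in G$ with
\[
[A]+\sum_i[R_i]=[B]+\sum_i[g_iR_i].
\]
Each atom of positive volume of the Boolean algebra generated by these solids occurs equally often on both sides. Hence $A\sqcup R\sim B\sqcup R$, for $R=\bigsqcup_iR_i$. Cutting $R$ into small pieces and cancelling them one at a time, we may assume that $2\vol(R)<\vol(A)$.

Set $X=A\sqcup R$. There is a solid $R'\subset X$ with $R'\sim R$ and $X\setminus R'\sim B$. The complement of $R\cup R'$ in $X$ has larger volume than $R$. Using a fine cubic grid, one finds in this complement a solid $R''\sim R$. Exchanging $R''$ first with $R$, and then with $R'$, one gets
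\[
A=X\setminus R\ \sim\ X\setminus R''\ \sim\ X\setminus R'\ \sim\ B.\qedhere
\]
\end{proof}

\end{document}
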